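\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conj}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Queens with arbitrary diagonals\\ and the K\'ezdy--Snevily conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An $n$-queens configuration is a permutation that meets each diagonal of the board at most once. We study the problem in which the diagonals are replaced by arbitrary permutations. We prove that for large $n$, given any $n-1$ permutations of $[n]$, some permutation agrees with each of them in at most one position. This is best possible for even $n$, and it proves the K\'ezdy--Snevily conjecture on covering radii for all large even $n$. The previous bound was about $3n/4$. Our result contains Montgomery's theorem that every large Latin square of order $n$ has a partial transversal of size $n-1$, and gives a short new proof of it. The argument combines the entropy of random walks with absorption and colour switching.
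\end{abstract}

\section{Introduction}

An $n$-queens configuration is a permutation of $[n]$ whose graph meets every diagonal of the $n\times n$ board at most once. Each diagonal is contained in the graph of a permutation. Suppose that instead of the diagonals we are given arbitrary permutations $\sigma_1,\dots,\sigma_m$ of $[n]$. We call a permutation \emph{rainbow} if it agrees with each $\sigma_s$ in at most one position. How large can $m$ be if a rainbow permutation is always to exist?

Glock, Munh\'a Correia and Sudakov~\cite{GMS} proved their theorem on $n$-queens completion by treating the diagonals as colours, so that every edge of $K_{n,n}$ carries a set of colours. Their rainbow matching lemma applies when all these sets have the same bounded size, two colours meet on boundedly many edges, and each colour class is smaller than the vertex degrees by a constant factor. Our question is about the same kind of colouring, with all three assumptions removed.

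The question is well known in the language of codes. Let $f(n,s)$ be the least size of a set $\Sigma$ of permutations of $[n]$ such that every permutation agrees with some member of $\Sigma$ in at least $s$ positions. In other words, $\Sigma$ has covering radius at most $n-s$ in the Hamming metric. A rainbow permutation always exists precisely when $m<f(n,2)$. It is known that $f(n,1)=\lfloor n/2\rfloor+1$, see~\cite{CK,CW}. For the next case, Cameron and Wanless~\cite{CW} recorded the following conjecture in 2005.

\begin{conj}[K\'ezdy and Snevily]\label{conj}
If $n$ is even then $f(n,2)=n$. If $n$ is odd then $f(n,2)>n$.
\end{conj}

This is a common strengthening of the conjectures of Ryser and Brualdi~\cite{CW}. The symbol classes of a Latin square of order $n$ are $n$ disjoint permutations, and a rainbow permutation for them is a transversal. So the odd case contains Ryser's conjecture that Latin squares of odd order have transversals. Next, extend these $n$ permutations to $[n+1]$ by a common fixed point. A rainbow permutation must avoid this point, and so it yields a partial transversal of size $n-1$. Thus the inequality $f(n+1,2)\ge n+1$ contains Brualdi's conjecture. After a long sequence of bounds (see e.g.~\cite{BVW,Wool,KPSY}), Brualdi's conjecture was proved for large $n$ by Montgomery~\cite{Mon23}.

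For even $n$ the addition table of $\mathbb Z_n$ has no transversal, so $f(n,2)\le n$. Wanless and Zhang~\cite{WZ} showed that $f(n,2)\le n+O(\log n)$ for all $n$. The lower bounds have remained a constant factor away. Cameron and Wanless obtained roughly $n/2$, and the best bound known to us is $f(n,2)>3n/4$, due to Hendrey and Wanless~\cite{HW}. Our main result closes this gap.

\begin{theorem}\label{thm:main}
For all sufficiently large $n$, any $n-1$ permutations of $[n]$ admit a rainbow permutation. Hence $f(n,2)\ge n$, with equality if $n$ is even.
\end{theorem}

We prove a stronger statement about $n$ permutations, which need not be distinct. A square $(i,j)\in[n]^2$ is \emph{free} if no $\sigma_s$ maps $i$ to $j$. There are no free squares exactly when the permutations form a Latin square.

\begin{theorem}\label{thm:stable}
For every $\alpha>0$ the following holds for sufficiently large $n$. Suppose that $n$ permutations of $[n]$ leave at least $\alpha n$ squares free, or leave six squares in distinct rows and columns free. Then they admit a rainbow permutation.
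\end{theorem}

Theorem~\ref{thm:main} follows by repeating one of the $n-1$ permutations, since at least $n$ squares are then free. We do not prove the odd case of Conjecture~\ref{conj}. By Theorem~\ref{thm:stable}, however, a large counterexample would have only $o(n)$ free squares, all lying in five rows and columns.

In Section~\ref{sec:reduction} we deduce Theorem~\ref{thm:stable} from two lemmas. The first is a matching lemma for nearly complete Latin squares, which we prove in Section~\ref{sec:matching}. The plan of that proof is Montgomery's~\cite{Mon23}: build an absorber for the edges of one colour, and then add the leftover vertices while carrying a bounded remainder. Our new ingredient is an entropy argument that produces absorbing gadgets of bounded size, where \cite{Mon23} uses sublinear expanders. We do not use the theorem of~\cite{Mon23} itself. The second lemma treats boards with a large matching of free squares, where a positive proportion of the squares may carry several colours. It is proved by a switching argument in Section~\ref{sec:free}. Section~\ref{sec:remarks} contains open problems.

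\section{Permutations and rainbow matchings}\label{sec:reduction}

Fix permutations $\sigma_1,\dots,\sigma_n$ of $[n]$. The square $(i,j)$ has \emph{colour} $s$ if $\sigma_s(i)=j$, and its \emph{multiplicity} $m(i,j)$ is the number of its colours. It is \emph{single} if $m(i,j)=1$ and \emph{multiple} if $m(i,j)\ge2$. A \emph{line} is a row or a column, and a \emph{matching} is a set of squares no two of which share a line. A matching is \emph{rainbow} if no two of its squares share a colour. We are looking for a rainbow matching of size $n$.

Each colour occurs once in each line, so the multiplicities in a line sum to $n$. Hence in every line
\begin{equation}\label{eq:line}
\sum_{e\text{ multiple}}(m(e)-1)=\text{the number of free squares}.
\end{equation}
In particular, a line has at least as many free squares as multiple ones.

Our first lemma is stated for hypergraphs. A \emph{tripartite} hypergraph has three vertex classes, and each edge has one vertex in each. It is \emph{linear} if any two vertices lie in at most one edge.

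\begin{lemma}[matching lemma]\label{lem:matching}
For every $\alpha>0$ there is $\eps>0$ such that the following holds for sufficiently large $n$. Let $\cH$ be a linear tripartite hypergraph with classes $R,C,S$ of size at most $n$ and with minimum degree at least $(1-\eps)n$.
\begin{enumerate}[label=\rm(\alph*)]
\item If $|R|=|C|=|S|-6$, then $\cH$ has a matching that covers $R\cup C$.
\item If $|R|=|C|=|S|+1$ and $X\subseteq R$ has size at least $\alpha n$, then $\cH$ has a matching that covers $S$ and leaves a vertex of $X$ uncovered.
\end{enumerate}
\end{lemma}

The table of $\mathbb Z_n$, with $n$ even, shows that some surplus of vertices is needed. Part (b), applied to a Latin square with one symbol deleted, already gives Brualdi's conjecture for large $n$.

\begin{lemma}\label{lem:free}
For every $\kappa>0$ the following holds for sufficiently large $n$. If $n$ permutations of $[n]$ leave a matching of at least $\kappa n$ squares free, then they admit a rainbow permutation.
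\end{lemma}

When Lemma~\ref{lem:free} does not apply, almost all squares are single. Each free square that we use saves a colour. On the other hand, we lose the colours that occur almost only on multiple squares. The following proof shows that the saving is always larger than the loss.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
We may assume $\alpha\le1/4$. Let $\eps$ be given by Lemma~\ref{lem:matching} for $\alpha/200$, and put $\rho=\min\{\eps/2,1/100\}$. Let $M_F$ be a largest matching of free squares, and let $k=|M_F|\ge1$. By Lemma~\ref{lem:free} we may assume $k\le\rho^3n$.

By K\"onig's theorem there are a set $A$ of rows and a set $B$ of columns, with $|A|+|B|=k$, that together contain all free squares. Each square of $M_F$ lies in exactly one of these lines. Let $W$ be the board with $A$ and $B$ deleted. A row outside $A$ has at most $|B|$ free squares, and a column outside $B$ has at most $|A|$.

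Let $y$ be the number of multiple squares in $W$, and let $x$ be the sum of $m(e)-1$ over these squares. By~\eqref{eq:line},
\[
y\le x\le\min\{|A|,|B|\}\,n\le kn/2 .
\]
Let $\mu(s)$ be the number of multiple squares in $W$ that have colour $s$, so that $\sum_s\mu(s)=x+y\le kn$. Call $s$ \emph{good} if $\mu(s)\le\rho n$, \emph{lost} if $\mu(s)\ge(1-\rho)n$, and \emph{intermediate} otherwise. At most $k/\rho\le\rho^2n$ colours are not good. The number $q$ of lost colours is at most $k/(1-\rho)$.

We extend $M_F$ to a rainbow matching $M_0$ in two steps. First we add $t$ squares all of whose colours are lost, where $t=0$ if $q\le0.9k$ and $t=\lceil k/20\rceil$ otherwise. To see that this is possible, suppose $q>0.9k$. The lost colours contribute at least $0.89kn$ to $x+y$, so $y\ge0.39kn$. Among these $y$ squares, at most $0.11kn$ have a colour that is not lost. At most $x-y\le0.11kn$ have multiplicity three or more, and at most $k^2\le0.01kn$ share a line with $M_F$. This leaves at least $0.16kn$ squares whose colour set consists of two lost colours. Each shares a line or a colour with at most $3n$ of them, counting itself, so we can choose $t$ of them greedily.

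Second, we add one single square of each intermediate colour. Such a colour has at least $\rho n-k$ single squares in $W$. Throughout this step the matching has size at most $2k+k/\rho\le2\rho^2n$, so again we can choose greedily.

Let $N=n-|M_0|$. No good colour appears on $M_0$, and the number of good colours is $N+u$, where
\[
u=k-q+t .
\]
For both values of $t$ we have $k/30\le u\le2k$. In particular $u\ge1$.

Let $\cH$ be the hypergraph whose vertices are the good colours and the lines not covered by $M_0$. Its edges are the single squares whose row, column and colour are all vertices. It is linear and tripartite. A line outside $A\cup B$ contains at least $n-2k$ single squares, and a good colour has at least $n-\rho n-2|M_0|$ single squares in uncovered lines. Hence $\cH$ has minimum degree at least $(1-2\rho)n$, and this remains true if we delete up to $2k$ colours.

If $u\ge6$, we delete all but $N+6$ colours and apply Lemma~\ref{lem:matching}(a). This completes $M_0$.

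Now suppose $u\le5$, so that $k\le150$. There are at least $\alpha n$ free squares. Indeed, otherwise $k\ge6$ by hypothesis, and \eqref{eq:line} gives $x+y\le2\alpha n\le n/2$. Then $q=0$ and $u=k\ge6$, a contradiction. So one of the lines in $A\cup B$ contains at least $\alpha n/150$ free squares. By symmetry we may assume that it is a column $c$. Let $(r_0,c)$ be its square in $M_F$. Add the row $r_0\notin A$ to $\cH$, with its edges defined as before, and delete all but $N+1$ colours. The degree bound still holds.

Let $X$ be the set of rows $r$ of this hypergraph for which $(r,c)$ is free. As $|M_0|=O(1)$, we have $|X|\ge\alpha n/200$. Apply Lemma~\ref{lem:matching}(b), with the $N$ columns in the role of $S$. We obtain a matching that covers these columns and all the rows except one row $r\in X$. Together with $M_0$, in which $(r_0,c)$ is replaced by $(r,c)$, it forms a rainbow matching of size $n$.
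\end{proof}

\section{Proof of the matching lemma}\label{sec:matching}

We use two results from the literature. The first is a quantitative form of the Pippenger--Spencer theorem.

\begin{theorem}[Molloy--Reed~\cite{MR}]\label{thm:MR}
For every $k$ there is $c_k$ such that the following holds when $\Delta/\Gamma$ is sufficiently large. If a $k$-uniform hypergraph has maximum degree at most $\Delta$, and any two vertices lie in at most $\Gamma$ edges, then its edges can be partitioned into at most $\bigl(1+c_k(\Delta/\Gamma)^{-1/k}\log^4(\Delta/\Gamma)\bigr)\Delta$ matchings.
\end{theorem}

\begin{lemma}[Montgomery~{\cite[Lemma 10.7]{Mon19}}]\label{lem:template}
For every sufficiently large $h$ there is a bipartite graph of maximum degree at most $40$, with classes $I$ and $J\cup J'$, such that $|I|=3h$, $|J|=|J'|=2h$, and for every $J''\subseteq J'$ of size $h$ there is a perfect matching between $I$ and $J\cup J''$.
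\end{lemma}

As in~\cite{GMS}, we obtain an almost perfect matching by taking the largest class of an edge colouring.

\begin{lemma}\label{lem:approx}
A linear tripartite hypergraph with classes of size $N$ and minimum degree at least $0.999N$ has a matching of size $N-O(N^{5/6})$.
\end{lemma}

\begin{proof}
Let $g$ be a real function on the vertices with the same mean $\bar g$ on all three classes. Give the edge $xyz$ the weight $(g(x)+g(y)+g(z)-2\bar g)/N$. The edges at a vertex $v$ cover all but $0.001N$ vertices of each other class, once each. So their total weight differs from $g(v)$ by at most $\|g\|_\infty/200$. The error is again a function with equal means on the three classes.

Start with $g=1$, repeat with the successive errors, and add up the weights. We obtain edge weights $w(e)\in[0,2/N]$ with total $1$ at every vertex. Keep each edge independently with probability $Nw(e)/2$. By Chernoff's bound, there is an outcome in which all degrees are $N/2\pm N^{2/3}$. Theorem~\ref{thm:MR} partitions this hypergraph into at most $N/2+O(N^{5/6})$ matchings, and the largest has the required size.
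\end{proof}

From now on $\cH$ is as in Lemma~\ref{lem:matching}, and $\gamma=1/200$. We call the vertices in $R$, $C$ and $S$ rows, columns and colours. Each class has size at least $(1-\eps)n$. A vertex set is \emph{matchable} if it is the union of a matching of $\cH$.

A \emph{domino} is a set consisting of one row and one column. A \emph{selector} for pairwise disjoint dominoes $e_1,\dots,e_k$ is a vertex set $W$, disjoint from all of them, such that $W\cup e_i$ is matchable for each $i$. Two dominoes are \emph{$L$-linked} if for every set $U$ of at most $n^{1-\gamma}$ vertices they have a selector of size at most $L$ that is disjoint from $U$.

We find selectors by a random walk. Pad each class with dummy vertices to size $n$. For each colour $s$, extend the partial bijection given by the edges through $s$ to a bijection $\pi_s$ from the padded rows to the padded columns. A \emph{position} is an ordered pair of distinct rows or an ordered pair of distinct columns. A \emph{step} with colour $s$ applies $\pi_s$ or $\pi_s^{-1}$ to both entries. It is \emph{genuine} if the two triples it uses are edges of $\cH$. Linearity gives the following for every position and every vertex set $U$:
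\begin{equation}\label{eq:step}
\text{at most $3|U|$ colours give a genuine step whose colour or new position meets $U$.}
\end{equation}

A \emph{random walk} $Z_0,s_1,Z_1,\dots,s_\ell,Z_\ell$ starts at a uniformly random position on a specified side, and uses independent uniformly random colours. Every $Z_i$ is uniform on its side, and the reversed walk is again a random walk. Each step is genuine with probability at least $1-4\eps$.

A walk is \emph{proper} if all its steps are genuine and no row, column or colour appears twice. If a walk of odd length $\ell$ goes from the rows $(x,x')$ to the columns $(y,y')$, then its \emph{end dominoes} are $\{x,y\}$ and $\{x',y'\}$. If the walk is proper, its colours and interior positions form a selector of size at most $3\ell$ for the end dominoes. Indeed, to cover $\{x,y\}$ we take the odd-numbered steps in the first coordinate and the even-numbered steps in the second. To cover $\{x',y'\}$ we do the opposite.

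The next lemma is the key step. Its proof rests on the fact that the information which the end of a walk carries about the first step is an increment of entropy. This is classical for random walks on groups~\cite{KV}.

\begin{lemma}\label{lem:linked}
For every $\delta>0$ there is $L$ such that the following holds if $\eps$ is sufficiently small and $n$ is sufficiently large. For $j\in\{1,3\}$, the end dominoes of a random walk of length $j$ starting in the rows are $L$-linked with probability at least $1-\delta$.
\end{lemma}

\begin{proof}
We write $H$ for entropy and take logarithms to base $2$. For a random walk starting on the side $V\in\{R,C\}$, put $h^V_u=H(Z_u\mid Z_0)\le2\log n$. If $V'$ is the other side, then
\[
0\le H(s_1\mid Z_0)-H(s_1\mid Z_0,Z_u)=H(Z_u\mid Z_0)-H(Z_u\mid Z_0,s_1)=h^V_u-h^{V'}_{u-1}.
\]
Let $\Delta_u$ be the sum of this quantity over both choices of $V$. The $\Delta_u$ are non-negative, and by telescoping their sum is at most $4\log n$. Put $K=\lceil40/(\gamma\delta)\rceil$. The intervals $[T/2,T]$ with $T\in\{3^2,\dots,3^{K+1}\}$ are disjoint, so one such $T$ satisfies
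\begin{equation}\label{eq:window}
\sum_{T/2\le u\le T}\Delta_u\le\frac{4\log n}{K}.
\end{equation}
By the Markov property, a random walk of length $T$ satisfies
\begin{equation}\label{eq:entropy}
H(s_i\mid Z_0,Z_{i-1},Z_T)=H(s_i\mid Z_{i-1},Z_T)\ge\log n-\Delta_{T-i+1}\qquad(1\le i\le T).
\end{equation}

Put $L=6\cdot3^{K+1}$ and $t=T-j$, which is even. Let $P=(Z_0,s_1,\dots,Z_T)$ be a random walk starting in the rows. Let $P'=(Z_0',s_1',\dots,Z'_T)$ be a conditionally independent copy of $P$ given $(Z_0,Z_T)$. Thus $P'$ is also a random walk, and it has the same ends as $P$.

The last $j$ steps of $P$ form a random walk from $Z_t$ to $Z_T$. If its end dominoes are not $L$-linked, let $U$ be a set of at most $n^{1-\gamma}$ vertices that witnesses this, chosen as a function of $(Z_t,Z_T)$. Otherwise let $U=\emptyset$. Let $U^*$ consist of $U$ and all rows, columns and colours of $P$. Consider the following events.
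\begin{enumerate}[label=(E\arabic*)]
\item Both $P$ and $P'$ are proper.
\item The colours $s_1,\dots,s_t$ and the positions $Z_0,\dots,Z_{t-1}$ avoid $U$.
\item The colours and interior positions of $P'$ avoid $U^*$.
\end{enumerate}
Suppose all three hold. Go from $Z_t$ back to $Z_0$ along $P$, and then to $Z_T$ along $P'$. This is a proper walk of odd length at most $2T$, and it gives a selector of size at most $L$ that avoids $U$. By the choice of $U$, the end dominoes must then be $L$-linked. It remains to bound the probability that one of the events fails.

By~\eqref{eq:step}, (E1) fails with probability at most $8T\eps+o(1)$. Given the last $j$ steps of $P$, the colours $s_t,\dots,s_1$ are independent and uniform. So \eqref{eq:step} also shows that the probability that (E1) holds and (E2) fails is $o(1)$.

For (E3), fix $i\le(T+1)/2$. Let $\Omega$ be the set of colours that give a genuine step from $Z'_{i-1}$ whose colour or new position meets $U^*$. This set is determined by $P$ and $Z'_{i-1}$, and $|\Omega|\le6n^{1-\gamma}$. Let $q_i$ be the probability that $s_i'\in\Omega$. Conditional independence and~\eqref{eq:entropy} give
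\[
\log n-\Delta_{T-i+1}\le H(s_i'\mid P,Z'_{i-1})\le1+q_i\log(6n^{1-\gamma})+(1-q_i)\log n .
\]
Hence $q_i\le(\Delta_{T-i+1}+4)/(\gamma\log n)$. By~\eqref{eq:window}, the sum of these probabilities is at most $4/(K\gamma)+o(1)$. The same argument for the reversed walks deals with the remaining colours and interior positions of $P'$. Altogether, the failure probability is at most $8T\eps+8/(K\gamma)+o(1)$, which is less than $\delta$ for small $\eps$.
\end{proof}

We now pass from selectors for two typical dominoes to selectors for any forty dominoes in a large family.

\begin{lemma}\label{lem:family}
For every $\delta>0$ there is $L'$ such that the following holds if $\eps$ is sufficiently small and $n$ is sufficiently large. There is a family $\cE$ of at least $(1-\delta)n$ pairwise disjoint dominoes with this property: for $1\le k\le40$, any $k$ members of $\cE$ have a selector of size at most $L'$ that avoids any given set of at most $n^{1-\gamma}/2$ vertices.
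\end{lemma}

\begin{proof}
Put $\theta=\min\{\delta/2,10^{-3}\}$, and let $L$ be given by Lemma~\ref{lem:linked} for $\theta^2$. For a colour $c$, let $\cE_c$ consist of the $n$ dominoes $\{x,\pi_c(x)\}$. For a domino $f=\{x,y\}$, where $x$ is the row, and colours $d,d'$, put
\[
f^{d,d'}=\{\pi_d^{-1}(y),\pi_{d'}(x)\}.
\]
The end dominoes of a random walk of length $1$ with colour $c$ are two random distinct members of $\cE_c$. Those of a random walk of length $3$ with colours $d,c,d'$ are $f^{d,d'}$ and $g^{d,d'}$, for random distinct $f,g\in\cE_c$. By averaging, we can fix $c$ so that each of these two pairs fails to be $L$-linked with probability at most $2\theta^2$. Let $\cE$ consist of the members of $\cE_c$ that are $L$-linked to all but at most $\theta n$ other members. Then $|\cE|\ge(1-2\theta)n$, and no member of $\cE$ contains a dummy vertex.

Let $e_1,\dots,e_k\in\cE$ be distinct, and let $U$ be the set to be avoided. Choose $f_1,\dots,f_k\in\cE_c$ and colours $d,d'$ independently and uniformly, and put $g_i=f_i^{d,d'}$. With probability at least $1-40(\theta+2\theta^2+4\eps)-o(1)>0$, all of the following hold:
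\begin{itemize}
\item $e_i$ and $f_i$ are $L$-linked for $i\le k$, and $g_i$ and $g_{i+1}$ are $L$-linked for $i<k$;
\item the two triples that define $g_i$ are edges of $\cH$, so that $f_i\cup g_i\cup\{d,d'\}$ is matchable;
\item $d\ne d'$, the dominoes $e_i,f_i,g_i$ are pairwise disjoint, and $d,d'$ and all $f_i,g_i$ avoid $U$.
\end{itemize}
For the last item, each chosen vertex is uniformly distributed, and dominoes with different indices are independent given $d,d'$. Linearity bounds the chance that $f_i$ meets $g_i$ while the second item holds.

Choose selectors for the $2k-1$ linked pairs, disjoint from each other, from $U$ and from everything chosen so far. Let $W$ be their union together with $d$, $d'$ and all $f_i$ and $g_i$. We check that $W\cup e_i$ is matchable. The selector of $e_i,f_i$ takes $e_i$, and for $l\ne i$ the selector of $e_l,f_l$ takes $f_l$. The set $f_i\cup g_i\cup\{d,d'\}$ is matchable by itself. Finally, the selector of $g_l,g_{l+1}$ takes $g_l$ if $l<i$, and takes $g_{l+1}$ if $l\ge i$.
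\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:matching}]
We may assume $\alpha\le1$. Put $\beta=\alpha/200$ and $\delta=\beta/100$. Let $\eps\le\delta/10$ be small enough for Lemma~\ref{lem:family}, and let $\cE$ be the family it provides. For $e,e'\in\cE$, possibly equal, we say that $e\to e'$ is an \emph{arc of colour $s$} if $s$, the row of $e$ and the column of $e'$ form an edge of $\cH$.

\medskip\noindent\emph{Step 1: units.}
A \emph{unit} consists of three dominoes of $\cE$ and three distinct colours that are the colours of a directed triangle on these dominoes. Its nine vertices form a matchable set. We first find disjoint units that cover almost everything.

For each triple of dominoes choose one of its two cyclic orders at random, and keep the resulting unit if there is one. This defines a $6$-uniform hypergraph on $\cE\cup S$ in which two vertices lie in at most $3n$ edges. A colour occurs on at most $n^2$ directed triangles. So by Chernoff's bound there is an outcome with maximum degree at most $(1/2+o(1))n^2$ and with at least $(1-4\delta)n^3/6$ edges. By Theorem~\ref{thm:MR} there are at least $(1-5\delta)n/3$ pairwise disjoint units. From now on, ``unit'' means one of these. Let $\cE^*$ and $S^*$ be the sets of dominoes and colours that they contain.

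\medskip\noindent\emph{Step 2: cycles, paths and links.}
Let $D=(d_1,\dots,d_j)$ be a list of distinct colours, with $0\le j\le7$. A \emph{$D$-walk} is a sequence $e_0\to e_1\to\dots\to e_j$ in $\cE^*$ whose arcs have colours $d_1,\dots,d_j$ in this order. It is determined by any one of its terms. Each colour appears on at least $(1-11\delta)n$ arcs within $\cE^*$, so there are at least $(1-\beta)n$ such walks. A $D$-walk is a \emph{$D$-path} if its terms are distinct. It is a \emph{$D$-cycle} if $j\ge1$, $e_j=e_0$ and there is no other repetition.

Call $D$ \emph{closing} if there are at least $\beta n$ $D$-cycles, and \emph{reduced} if no interval of $D$ is closing. A walk that is not a path contains a cycle for one of at most $28$ intervals. So a reduced list $D$ has at least $(1-29\beta)n$ $D$-paths. In case (b), at least $\beta n$ of them end in a domino whose row is in $X$.

Let $x$ be a row, $y$ a column and $D$ a reduced list. An \emph{$(x,y,D)$-link} consists of a $D$-path $e_0\to\dots\to e_j$, a further domino $g\in\cE^*$, and three edges of $\cH$. These edges join $x$ to the column of $e_0$, the row of $e_j$ to the column of $g$, and the row of $g$ to $y$. We require their colours $s,s',s''$ to lie in three different units, and we call them the \emph{new colours} of the link.

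There are at least $n^2/2$ such links. Indeed, for at least $(1-30\beta)n$ paths the first edge exists and has its colour in $S^*$. For each of these, at least $(1-\beta)n$ dominoes $g$ give the other two edges with colours in $S^*$. By linearity, only $O(n)$ choices have $g$ on the path or two new colours in one unit.

A cycle, path or link \emph{involves} the units that contain its dominoes or its new colours. There are at most $12$ of these. The \emph{tasks} are the following families: the $D$-cycles for a closing list $D$; the $(x,y,D)$-links for given $x$, $y$ and reduced $D$; and, in case (b), the $D$-paths ending in a row of $X$ for a reduced list $D$. A unit is involved in $O(1)$ members of a task of cycles or paths, and in $O(n)$ members of a task of links. So every task has $\Omega(n)$ members that involve pairwise disjoint sets of units.

Put $p=n^{-2\gamma}$. Independently, declare each unit \emph{reserved} with probability $p$, \emph{open} with probability $p$, and neither otherwise. A cycle, path or link is \emph{active} if the units of its new colours (if any) are reserved and all other units that it involves are open. This has probability at least $p^{12}=n^{-0.12}$. There are only polynomially many tasks. By Chernoff's bound we can therefore fix an outcome with $\Theta(pn)$ units of each kind in which
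\begin{equation}\label{eq:active}
\text{every task has at least $n^{0.87}$ active members involving disjoint sets of units.}
\end{equation}
Let $F$ be the set of dominoes in reserved or open units, and let $Q$ be the set of colours in reserved units. Put $m=|F|-|Q|$.

\medskip\noindent\emph{Step 3: the absorber.}
Apply Lemma~\ref{lem:template} with $h=|F|$. Identify $h$ vertices of $J'$ with the dominoes of $F$. Identify $J$ and another $h-m$ vertices of $J'$ with distinct dominoes of $\cE\setminus F$, and delete the remaining $m$ vertices of $J'$. For each vertex of $I$, choose a selector for the dominoes adjacent to it. As $h=O(n^{1-2\gamma})$, Lemma~\ref{lem:family} lets us choose the selectors disjoint from each other, from $Q$ and from all these dominoes.

Let $A$ be the union of the selectors and of the $3h-m$ dominoes taken from $\cE\setminus F$. The perfect matchings in Lemma~\ref{lem:template} tell us which domino each selector should take. They show that
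\begin{equation}\label{eq:absorb}
\text{$A$ together with any $m$ dominoes of $F$ is matchable.}
\end{equation}
In particular $A$ has equally many rows and columns, and $m$ more colours than rows. So $A$, the dominoes of $F$ and the colours of $Q$ together contain the same number of vertices from each class.

\medskip\noindent\emph{Step 4: the matching.}
Set these $o(n)$ vertices aside. Also set aside six more colours in case (a), and one more row and one more column in case (b). The remaining classes have equal size, and Lemma~\ref{lem:approx} gives a matching that covers all but $O(n^{5/6})$ of their vertices. Group the uncovered ones into triples $(x,y,d)$ consisting of a row, a column and a colour. In case (a), let $D$ be the list of the six extra colours. In case (b), let $D$ be empty, and treat the extra row and column as one more group $(x,y)$.

We process the groups one at a time. We always choose active members of tasks that involve no unit involved earlier. There will be $O(n^{5/6})$ choices in total, so this is possible by~\eqref{eq:active}. For the current group we do the following.
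\begin{enumerate}[label=(\roman*)]
\item Append the colour $d$, if there is one, to $D$.
\item While $D$ has a closing interval $D'$, add the edges of an active $D'$-cycle to the matching and delete $D'$ from $D$.
\item Add the edges of an active $(x,y,D)$-link to the matching. Replace $D$ by the list of the six other colours in the three units that contain its new colours.
\end{enumerate}
The added edges are disjoint from each other and from all earlier edges, because their dominoes and new colours come from units not involved before. They cover the current group, the old list, the new colours, and some entire dominoes of $F$. Hence, after each round, $D$ lists exactly the uncovered colours among the extra colours, the processed groups and the reserved units involved so far.

When all groups have been processed, in case (a) we leave the six colours of $D$ uncovered. In case (b) we apply (ii) once more, and then add the edges of an active $D$-path $e_0\to\dots\to e_j$ that ends in a row of $X$. We leave the column of $e_0$ and the row of $e_j$ uncovered. In both cases we call the vertices just left uncovered \emph{spare}. Finally, we cover each reserved unit that has not been involved by its own three edges.

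The uncovered vertices are now the spare ones, the set $A$, and the vertices of some set $F'\subseteq F$ of dominoes. The spare vertices account exactly for the differences between $|R|$, $|C|$ and $|S|$. So $A$ and $F'$ together have equally many vertices in each class, which means that $|F'|=m$. By~\eqref{eq:absorb} we can cover them as well. The resulting matching misses only the spare vertices.
\end{proof}

\section{Many free squares}\label{sec:free}

We return to the notation of Section~\ref{sec:reduction} and prove Lemma~\ref{lem:free}. The idea is to release the colours of a rainbow matching in rounds, by switching along cycles whose colours are unused or have already been released. Arguments of this kind go back to~\cite{BVW,Wool}, and robust versions appear in~\cite{KY,Pok}. We show that the process can stop early only if the board has a triangular structure, which~\eqref{eq:line} will rule out.

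Let $G$ be a set of squares of multiplicity at most $m_0$, and consider a rainbow matching in $G$. Pair up its uncovered rows and columns arbitrarily, and call these pairs \emph{gaps}. Gaps have no colours and are not regarded as squares. Let $M$ consist of the matching and the gaps, so that every line belongs to exactly one of the $n$ members of $M$.

A \emph{switch} of size $\ell$ replaces $\ell$ members of $M$ by $\ell$ squares of $G$ that cover the same lines, in such a way that the squares again form a rainbow matching. A switch that removes a gap enlarges the matching. A member $e$ of $M$ is \emph{$K$-removable} if, for every set $U$ of at most $n/K$ lines and colours, some switch of size at most $K$ removes $e$, removes no other member with a line in $U$, and adds no square with a colour in $U$.

For $T\subseteq M$, let $Z(T)$ be the set of colours on members of $T$. Let $D(T)$ be the digraph on $M$ with an arc $e\to f$, for $e\ne f$, if the square in the row of $e$ and the column of $f$ lies in $G$ and has no colour in $Z(T)$. We identify each arc with its square.

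\begin{lemma}\label{lem:compose}
For all $m_0,K,L$ and $\beta>0$ there is $K'$ such that the following holds for large $n$. Suppose that every coloured square in $M\setminus T$ is $K$-removable. If $e\in T$ lies on at least $\beta n^{j-1}$ directed cycles of length $j$ in $D(T)$, where $3\le j\le L$, then $e$ is $K'$-removable.
\end{lemma}

\begin{proof}
Let $|U|\le n/K'$. Form $U^+$ by adding to $U$ the colours of all members of $M$ that have a line in $U$. Then $|U^+|\le(m_0+1)|U|$. At most $2L|U^+|n^{j-2}$ of the cycles pass through a member other than $e$ with a line in $U$, or have an arc with a colour in $U^+$. At most $L^2m_0n^{j-2}$ have two arcs with a common colour. Indeed, as $j\ge3$, some member other than $e$ is an end of exactly one of the two arcs, and it has at most $m_0$ choices once the others are fixed. For large $K'$ we can thus choose a cycle of neither kind. Replace its members by its arcs.

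Let $f_1,\dots,f_r$, with $r\le Lm_0$, be the members of $M$ off the cycle that share a colour with one of its arcs. They lie outside $T$ and have no line in $U$. For $i=1,\dots,r$, choose a switch of $M$ of size at most $K$ that removes $f_i$. As the set to be avoided, take $U$ together with the lines of the cycle, of $f_1,\dots,f_r$ and of the earlier switches, and the colours of all squares added so far. For large $K'$ this set has size at most $n/K$.

The cycle and the $r$ switches use disjoint sets of lines, and the squares they add have disjoint colour sets. Each added colour was unused or belonged to a member that has been removed. So together they form a switch of size at most $L+Lm_0K$ with the required properties.
\end{proof}

\begin{lemma}\label{lem:cycles}
For every $\zeta>0$ there are $L$ and $\beta>0$ such that the following holds for large $n$. From any digraph $D$ on $n$ vertices we can delete at most $\zeta n^2$ arcs so that every vertex that still lies on a directed cycle lies on at least $\beta n^{j-1}$ directed cycles of length $j$ in $D$, for some $3\le j\le L$.
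\end{lemma}

\begin{proof}
Let $\xi$ be much smaller than $\zeta$. By the regularity lemma for digraphs~\cite{AS}, the vertices have an equitable partition into a bounded number of parts, at least $1/\xi$, such that the arcs from one part to another are $\xi$-regular for all but a $\xi$-fraction of the ordered pairs. Delete the arcs inside parts, in irregular pairs and in pairs of density below $\zeta/4$. The remaining pairs define a reduced digraph on the parts.

For each part $V$ on a directed cycle of the reduced digraph, fix such a cycle and go round it twice. This gives a closed walk $V,V_1,\dots,V_{j-1},V$ of bounded length $j\ge4$. All but $2\xi|V|$ vertices $v\in V$ have at least $\zeta|V_1|/8$ out-neighbours in $V_1$ and at least $\zeta|V_{j-1}|/8$ in-neighbours in $V_{j-1}$. Delete all arcs at the exceptional vertices. In total we have deleted at most $\zeta n^2$ arcs.

Let $v\in V$ be non-exceptional. By regularity and induction on $i\ge2$, all but $\xi|V_i|$ vertices of $V_i$ are reached from $v$ by $\Omega(n^{i-1})$ walks through $V_1,\dots,V_{i-1}$ in $D$. Taking $i=j-1$, we see that $v$ lies on $\Omega(n^{j-1})$ closed walks of length $j$. All but $O(n^{j-2})$ of them are cycles. Finally, a vertex that still lies on a cycle is non-exceptional, and its part lies on a cycle of the reduced digraph.
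\end{proof}

\begin{lemma}\label{lem:order}
For all $m_0$ and $\eta>0$ there is $K$ such that the following holds for large $n$. There is a set $T\subseteq M$ of gaps and coloured squares such that all gaps and coloured squares in $M\setminus T$ are $K$-removable. Moreover, if $|T|>6\eta n$, then there are an ordering of $M$ and members $e,f\in T$ such that
\begin{enumerate}[label=\rm(\roman*)]
\item at least $|T|-6\eta n$ members of $T$ lie between $e$ and $f$, inclusive, with $e$ not after $f$;
\item $D(T)$ has at most $\eta n$ arcs from $e$ to later members, and at most $\eta n$ arcs from earlier members to $f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\zeta=\eta^2$, and start with $T$ equal to the set of all gaps and coloured squares in $M$. Delete arcs from $D(T)$ as in Lemma~\ref{lem:cycles}. If at least $\zeta n$ members of $T$ still lie on directed cycles, then they are removable by Lemma~\ref{lem:compose}. In that case we drop them from $T$ and start again with the new digraph $D(T)$. This happens at most $1/\zeta$ times, so the parameter of removability stays bounded.

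When the process stops, also delete all arcs at the members of $T$ that still lie on cycles. At most $3\zeta n^2$ arcs of $D(T)$ have now been deleted, and each member of $T$ is a strong component of what remains. Order $M$ so that all remaining arcs between different components go from later members to earlier ones. At most $6\eta n$ members are incident with more than $\eta n$ deleted arcs. Let $e$ and $f$ be the first and the last of the other members of $T$.
\end{proof}

We apply Lemma~\ref{lem:order} twice. The first application uses no multiple squares and gives an almost perfect matching with many unused colours. The second uses squares of bounded multiplicity to fill the remaining gaps.

\begin{lemma}\label{lem:almost}
For every $\eta>0$ the following holds for large $n$. Let $k$ be the largest size of a matching of free squares. Then there is a rainbow matching of size at least $(1-9\eta)n$ that consists of $k$ free squares and of single squares.
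\end{lemma}

\begin{proof}
By K\"onig's theorem, there are a set $A$ of rows and a set $B$ of columns, with $|A|+|B|=k$, that contain all free squares. Let $G$ consist of the free squares that lie in exactly one of these lines and the single squares that lie in none of them. A largest matching of free squares lies in $G$ and covers $A\cup B$. Take a largest rainbow matching in $G$ that covers $A\cup B$. It has exactly $k$ free squares.

Form $M$, let $g$ be the number of gaps, and apply Lemma~\ref{lem:order} with $m_0=1$. By maximality no gap is removable. So $|T|=g+z$, where $z=|Z(T)|$. The lines of the members of $T$ lie outside $A\cup B$. We may assume $|T|>6\eta n$, since otherwise $g\le6\eta n$.

Let $b$ be the number of members before $e$ whose column is in $B$. Let $a$ be the number of members after $f$ whose row is in $A$. Each free square in the row of $e$ lies in a column of $B$ and is an arc of $D(T)$. By (ii) there are at most $b+\eta n$ such squares. By~\eqref{eq:line}, this row has at most $b+\eta n$ multiple squares.

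At least $|T|-6\eta n-1+a$ members after $e$ have their column outside $B$. The row of $e$ has no free squares in these columns, so it has at least $|T|-7\eta n-1+a-b$ single squares in them. By (ii), all but $\eta n$ of those have their colour in $Z(T)$, and their colours are distinct. Hence
\[
z\ge|T|-8\eta n-1+a-b .
\]
The same argument for the column of $f$ gives $z\ge|T|-8\eta n-1+b-a$. Adding the two inequalities shows that $g=|T|-z\le8\eta n+1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:free}]
We may assume $\kappa\le1$. Put $m_0=\lceil20/\kappa\rceil$ and $\eta=\kappa/(200m_0)$, and let $G$ be the set of all squares of multiplicity at most $m_0$. Each line has at most $\kappa n/20$ squares outside $G$. The \emph{weight} of a matching is the sum of $2m(e)-1$ over its coloured squares $e$.

We claim that there is $K'=K'(\kappa)$ with the following property. Every rainbow matching in $G$ of size less than $n$ and weight at most $(1-\kappa/2)n$ can be enlarged by a switch of size at most $K'$.

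Form $M$, apply Lemma~\ref{lem:order}, and put $z=|Z(T)|$. Then $2z-|T|$ is at most the weight of the matching. Suppose that $|T|>6\eta n$. At most $z$ squares in a line have a colour in $Z(T)$. So by (ii), at most $z+\eta n+\kappa n/20$ members come after $e$, and at most the same number come before $f$. By (i), these two numbers sum to at least $n+|T|-6\eta n-2$. Therefore
\[
2z-|T|\ge n-8\eta n-\kappa n/10-2>(1-\kappa/2)n,
\]
a contradiction. Thus $|T|\le6\eta n$ and $z\le6\eta m_0n\le0.03n$. It follows that all in-degrees and out-degrees of $D(T)$ are at least $0.9n$, so every member of $M$ lies on at least $n^2/2$ directed triangles. By Lemma~\ref{lem:compose}, the gaps in $T$ are removable too. This proves the claim.

By Lemma~\ref{lem:almost}, applied with a sufficiently small constant, there is a rainbow matching of free and single squares that has at least $\kappa n$ free squares and at most $\kappa n/(4m_0K')$ gaps. Its weight is at most $(1-\kappa)n$. Each application of the claim removes a gap and raises the weight by at most $2m_0K'$. So the weight never exceeds $(1-\kappa/2)n$, and we reach a rainbow matching of size $n$.
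\end{proof}

\section{Concluding remarks}\label{sec:remarks}

We have shown that $f(n,2)=n$ for large even $n$. Together with~\cite{WZ}, our bound gives $n\le f(n,2)\le n+O(\log n)$ for large odd $n$. The odd case of Conjecture~\ref{conj} remains open, as does Ryser's conjecture. Theorem~\ref{thm:stable} suggests that Latin squares are the only difficulty.

\begin{problem}
Let $n$ be large. Do any $n$ permutations of $[n]$ that leave at least one square free admit a rainbow permutation?
\end{problem}

A positive answer would make the two conjectures equivalent for large odd $n$. The case left open here is that of $o(n)$ free squares contained in five lines.

Montgomery~\cite{Mon23} also found partial transversals of size $n-1$ in Latin arrays, where the number of symbols is unrestricted. This suggests replacing our bound on the number of colours by a local one.

\begin{problem}
Let $n$ be large, and suppose we are given any number of partial permutations of $[n]$. Assume that each row and each column of the board meets at most $n-1$ of them. Is there a permutation that agrees with each in at most one position?
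\end{problem}

Finally, our value of $n$ beyond which Theorem~\ref{thm:main} holds is enormous, because Lemma~\ref{lem:cycles} uses the regularity lemma. A proof for all $n$ would settle Brualdi's conjecture in full.

\end{document}
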